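\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[bookmarksnumbered,colorlinks,linktocpage]{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Oc}{\mathbb{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fx}[2]{\left\langle #1,#2\right\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[The Osserman conjecture in dimension 16]{Para-linear inner products and the Osserman conjecture in dimension 16}
\author{Claude}
\date{Autonomous unpublished manuscript}

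\begin{abstract}
Osserman conjectured that a Riemannian manifold whose Jacobi operators have constant eigenvalues on the unit tangent bundle is flat or locally rank-one symmetric. Dimension $16$, the dimension of the Cayley plane, has remained undecided. Nikolayevsky reduced this case to a conjecture on algebraic curvature tensors, and we prove that conjecture here. We view an Osserman tensor as a quadratic expression in an unknown para-linear inner product and set out to recover the inner product. A computation in the Witt group shows that every eigenprojection of the Jacobi operator, multiplied by $|X|^2$, is a quadratic polynomial in $X$. Each such projection defines an isoparametric hypersurface in $S^{31}$, and the classification of these hypersurfaces yields either the required inner product or the Cayley plane. As a consequence, the Osserman conjecture holds in every dimension, and its conformal version holds in every dimension greater than $4$.
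\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Can the two-point homogeneous spaces be recognized from the spectrum of the Jacobi operator? In a flat or rank-one symmetric space, the operator
$$R_X\colon Y\mapsto R(Y,X)X$$
has the same eigenvalues for all unit tangent vectors $X$. A Riemannian manifold with this property is called an \textbf{Osserman manifold}. Osserman \cite{Osserman} conjectured that every such manifold is flat or locally rank-one symmetric.

Chi \cite{Chi88} proved the conjecture in dimension $4$ and in dimensions not divisible by $4$. Gilkey, Swann and Vanhecke \cite{GSV} proposed to classify the possible curvature tensors at a single point, and then to use the second Bianchi identity. Nikolayevsky \cite{N04,N05} carried this out in all dimensions other than $16$. In dimension $16$ he treated the case where no eigenvalue has multiplicity $7$, $8$ or $9$ \cite{N06}. He later completed the differential-geometric half of the program \cite{N12}, subject to a conjecture about the following notion.

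\begin{mydef}\label{def:structures}
An algebraic curvature tensor $R$ on a Euclidean space $V$ is \textbf{Osserman} if the eigenvalues of $R_X$ are constant on the unit sphere. Write $X\otimes X$ for the operator $Y\mapsto (X,Y)X$.
\begin{enumerate}
\item $R$ has a \textbf{Clifford structure} if there are anticommuting orthogonal complex structures $J_1,\dots,J_\nu$, with $\nu\geqslant0$, and real numbers $\lambda,\mu_1,\dots,\mu_\nu$ such that
\begin{equation}\label{eq:cliff}
R_X=\lambda\big(|X|^2I-X\otimes X\big)+\sum_{s=1}^{\nu}\mu_s\,J_sX\otimes J_sX .
\end{equation}
\item $R$ has a \textbf{Cayley structure} if $\dim V=16$ and, up to an isometry of $V$, it is a linear combination of the curvature tensors of $S^{16}$ and $\Oc P^2$.
\end{enumerate}
\end{mydef}

Both kinds of tensors are Osserman. Conjecture A of \cite{N12} asserts that there are no others on $\R^{16}$. To our knowledge, it has remained open for the multiplicities $7$, $8$, $9$. The difficulty is that the Cayley plane has no Clifford structure, although its multiplicities $7$ and $8$ also occur for tensors of the form \eqref{eq:cliff}. The operators $J_s$ therefore cannot be produced from the multiplicities alone.

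Clifford structures can be described using an idea of Huo and Ren \cite{HR}. In an octonionic Hilbert space the functionals $\fx{\cdot}{Y}$ fail to be linear over the scalars, but they are \textbf{para-linear}:
$$\re\fx{pX}{Y}=\re\big(p\fx{X}{Y}\big).$$
Huo and Ren show that this condition determines the inner product from real data. Only the real part of a product of scalars occurs in it. It therefore makes sense for scalars in $\R\oplus\R^\nu$ with $\nu$ arbitrary, where no division algebra is available. In this language, \eqref{eq:cliff} says that the sectional curvature is a quadratic function of a para-linear inner product.

We phrase Conjecture A as a representation problem. To an eigenvalue of $R_X$, with eigenprojection $\pi(X)$, we attach the real function
$$h(X,Y)=(X,Y)^2+|X|^2\,|\pi(X)Y|^2,$$
and we ask whether $h(X,Y)=|\fx{X}{Y}|^2$ for some para-linear inner product. There are two obstacles.

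First, $h$ is a priori a rational function, with a pole of possibly high order along the quadric $|X|^2=0$. We show that it is a polynomial. Working modulo $|X|^2$, and using the level of the function field of this quadric, goes back to Wood \cite{Wood} and, for the Osserman problem, to Nikolayevsky \cite{N05}. What we add is an exact computation of the quadratic form carried by each eigenspace. It rests on a theorem of Kahn and Sujatha \cite{KS}.

Second, the inner product has to be recovered from its modulus. We observe that
$$\big(|X|^2+|Y|^2\big)^2-2\big(|X|^2-|Y|^2\big)^2-8h(X,Y)$$
is a Cartan--M\"unzner polynomial on $\R^{32}$. When $h=|\fx{X}{Y}|^2$, this is the polynomial of Ozeki--Takeuchi \cite{OT} and Ferus--Karcher--M\"unzner \cite{FKM}. The classification of isoparametric hypersurfaces with four principal curvatures, completed by Chi \cite{ChiIV}, lets us reverse their construction. The Cayley plane appears at this step.

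\begin{thm}\label{thm:alg}
Every Osserman algebraic curvature tensor on $\R^{16}$ has a Clifford structure or a Cayley structure.
\end{thm}

A manifold is \textbf{pointwise Osserman} if its curvature tensor is Osserman at each point, the eigenvalues being allowed to vary with the point. It is \textbf{conformally Osserman} if the same holds for its Weyl tensor \cite{BG}. All manifolds are assumed smooth and connected. Together with the results quoted above, Theorem \ref{thm:alg} gives the following.

\begin{thm}\label{thm:geom}
\leavevmode
\begin{enumerate}
\item Every Osserman manifold is flat or locally isometric to a rank-one symmetric space. In dimension $16$ it suffices that the manifold be pointwise Osserman.
\item Every conformally Osserman manifold of dimension $n>4$ is locally conformally equivalent to a Euclidean space or to a rank-one symmetric space.
\end{enumerate}
\end{thm}

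The new content of this article is Theorem \ref{thm:alg}. The passage from tensors to manifolds is Nikolayevsky's. It is stated in Section \ref{sec:prelim}, along with the other results that we quote.

\section{Preliminaries}\label{sec:prelim}

From now on $V=\R^{16}$, with inner product $(\cdot,\cdot)$, and
$$q(X)=|X|^2=x_1^2+\dots+x_{16}^2 .$$

\subsection{Clifford systems}

A \textbf{Clifford system} on a Euclidean space is a family of symmetric operators $S_0,\dots,S_r$, with $r\geqslant 1$, such that
$$S_\alpha S_\beta+S_\beta S_\alpha=2\delta_{\alpha\beta}I .$$
Each $S_\alpha$ is orthogonal and has trace zero. An orthogonal change of the index $\alpha$ gives another Clifford system and preserves the quartic $\sum_\alpha(S_\alpha z,z)^2$.

By the Hurwitz--Radon theorem, $V$ carries at most $8$ anticommuting orthogonal complex structures. A Clifford system $A_0,\dots,A_8$ exists on $V$, but on no nonzero space of smaller dimension. It is unique up to an isometry of $V$ and an orthogonal change of the index. The product $A_0A_1\cdots A_8$ is a symmetric involution commuting with every $A_\alpha$, so that
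\begin{equation}\label{eq:volume}
A_0A_1\cdots A_8=\pm I .
\end{equation}
For a unit vector $e\in\R^9$ put $A_e=\sum e_\alpha A_\alpha$. The $8$-dimensional spaces $\ker(A_e-I)$ are the octonionic lines of $V=\Oc^2$. A unit vector $X$ lies on exactly one of them, denoted by $L_X$, namely the one with $e_\alpha=(A_\alpha X,X)$. Hence
\begin{equation}\label{eq:cayley}
C(X)=\frac12\Big(|X|^2I+\sum_{\alpha=0}^8(A_\alpha X,X)A_\alpha\Big)-X\otimes X
\end{equation}
is, for unit $X$, the orthogonal projection onto $L_X\cap X^\perp$.

\subsection{Osserman tensors}

The Jacobi operator $R_X$ is symmetric, is quadratic in $X$, satisfies $R_XX=0$, and determines $R$. For $\Oc P^2$ and unit $X$, it has eigenvalue $4$ on $L_X\cap X^\perp$ and eigenvalue $1$ on $L_X^\perp$; see \cite{BrownGray}. Thus $R$ has a Cayley structure if and only if
\begin{equation}\label{eq:cayleystructure}
R_X=\lambda\big(|X|^2I-X\otimes X\big)+\mu\,C(X)
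\end{equation}
for some $\lambda,\mu\in\R$ and some Clifford system $A_0,\dots,A_8$.

\begin{thm}[\cite{N10,N12}]\label{thm:N}
Assume that every Osserman algebraic curvature tensor on $\R^{16}$ has a Clifford structure or a Cayley structure. Then every conformally Osserman manifold of dimension $n>4$ is locally conformally equivalent to a Euclidean space or to a rank-one symmetric space.
\end{thm}

\subsection{Witt groups}

Our reference for quadratic forms is \cite{Lam}. We write $[a]$ for the one-dimensional form $ax^2$, and $m[a]$ for the orthogonal sum of $m$ copies of it.

Let $Q\subset\PP^{15}_\R$ be the quadric $q=0$, and let
$$K=\R(\PP^{15}),\qquad k=\R(Q)$$
be the two function fields. Put $\varpi=q/x_1^2\in K$. It is a uniformizer for the valuation $v$ of $K$ along $Q$, whose residue field is $k$. Let
$$\partial\colon W(K)\to W(k)$$
be the second residue map, so that $\partial[u]=0$ and $\partial[u\varpi]=[\bar u]$ when $v(u)=0$. It does not change if $x_1$ is replaced by another coordinate.

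\begin{thm}[Cassels, Pfister; see {\cite[Chapters IX--XI]{Lam}}]\label{thm:CP}
\leavevmode
\begin{enumerate}
\item $\varpi$ is not a sum of $15$ squares in $K$.
\item $16[\varpi]\cong16[1]$ over $K$.
\item The field $k$ has level $8$. In particular, $8[1]$ is anisotropic over $k$, and $[1]$ has order $16$ in $W(k)$.
\end{enumerate}
\end{thm}

Let $Z$ be a smooth projective real variety. A class in $W(\R(Z))$ is \textbf{unramified} if its second residue vanishes at every prime divisor of $Z$. By purity \cite{OP}, this agrees with the definition by discrete valuations.

\begin{thm}\label{thm:KS}
\leavevmode
\begin{enumerate}
\item Every unramified class in $W(K)$ is an integer multiple of $[1]$.
\item Every unramified class in $W(k)$ is an integer multiple of $[1]$.
\item If the second residues of $\varphi\in W(K)$ vanish at all prime divisors of $\PP^{15}_\R$ other than $Q$, then $\partial\varphi$ is unramified on $Q$.
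\end{enumerate}
\end{thm}

Assertion (1) is the standard consequence of Milnor's exact sequence for a rational function field. Assertion (2) is the theorem of Kahn and Sujatha \cite{KS} that the unramified Witt ring of a Pfister quadric comes from the ground field, applied to the Pfister form $16[1]$. Assertion (3) holds because two consecutive differentials of the Gersten--Witt complex of $\PP^{15}_\R$ compose to zero \cite{BW}.

\subsection{Isoparametric polynomials}

\begin{thm}\label{thm:iso}
Let $n_1,n_2$ be positive integers with $n_1+n_2=15$. Let $F$ be a homogeneous quartic on $\R^{32}$ such that
\begin{equation}\label{eq:CM}
|\nabla F|^2=16|z|^6,\qquad \Delta F=8(n_2-n_1)|z|^2 .
\end{equation}
Then there is a Clifford system $S_0,\dots,S_r$ on $\R^{32}$ such that
$$\pm F(z)=|z|^4-2\sum_{\alpha=0}^r(S_\alpha z,z)^2 .$$
\end{thm}

This combines two results. By M\"unzner \cite{Munzner}, the regular level sets of $F$ in $S^{31}$ are isoparametric hypersurfaces with four principal curvatures, and they determine $F$ up to sign. By the work of Cecil--Chi--Jensen \cite{CCJ}, Immervoll \cite{Immervoll} and Chi \cite{ChiII,ChiIII,ChiIV}, every such hypersurface in a sphere comes from a Clifford system as in \cite{FKM}, apart from two homogeneous families that lie in $S^9$ and $S^{19}$.

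\section{Para-linear inner products and projection fields}\label{sec:para}

\subsection{Para-linear inner products}

Let $\A$ be a Euclidean space with orthonormal basis $e_0=1,e_1,\dots,e_\nu$. Conjugation, real part and imaginary part are defined as for the octonions. We do not multiply elements of $\A$. We only need the number
$$\re(pp'):=(\bar p,p').$$
Let $J_1,\dots,J_\nu$ be skew-symmetric operators on $V$, and let $J_0=I$. We let $p=\sum p_se_s\in\A$ act by $pX=\sum p_sJ_sX$.

For octonionic modules, the formula in the next lemma is the one used by Huo and Ren \cite{HR}, and \eqref{eq:axiomf} is an axiom of Goldstine and Horwitz \cite{GH}.

\begin{lemma}\label{lem:para}
There is exactly one bilinear map $\fx{\cdot}{\cdot}\colon V\times V\to\A$ with real part $(\cdot,\cdot)$ that satisfies
$$\re\fx{pX}{Y}=\re\big(p\fx{X}{Y}\big)$$
for all $p\in\A$ and $X,Y\in V$. It is given by
$$\fx{X}{Y}=\sum_{s=0}^\nu(X,J_sY)\,e_s .$$
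Moreover, the identity
\begin{equation}\label{eq:axiomf}
\fx{pY}{Y}=p\,|Y|^2\qquad(p\in\A,\ Y\in V)
\end{equation}
holds if and only if $J_1,\dots,J_\nu$ are anticommuting orthogonal complex structures.
\end{lemma}

\begin{proof}
The first condition is linear in $p$. For $p=\overline{e_s}$ it says that the $e_s$-component of $\fx{X}{Y}$ equals $(\overline{e_s}X,Y)=(X,J_sY)$. This gives existence and uniqueness.

Identity \eqref{eq:axiomf} means that $(J_sY,J_tY)=\delta_{st}|Y|^2$ for all $s,t$ and $Y$. This is automatic for $s=0$ or $t=0$. For $s,t\geqslant1$ it is equivalent to $J_sJ_t+J_tJ_s=-2\delta_{st}I$.
\end{proof}

When \eqref{eq:axiomf} holds, we call $\fx{\cdot}{\cdot}$ a \textbf{para-linear inner product}.

\subsection{Projection fields}

\begin{mydef}
A \textbf{projection field} of rank $m$ is a homogeneous quadratic map $P$ from $V$ to the symmetric operators on $V$ such that
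$$P(X)^2=|X|^2P(X),\qquad P(X)X=0,\qquad \tr P(X)=m|X|^2 .$$
Its \textbf{complement} is the projection field of rank $15-m$ given by
$$P^\perp(X)=|X|^2I-X\otimes X-P(X).$$
\end{mydef}

\begin{eg}
A para-linear inner product with values in $\R\oplus\R^\nu$ defines a projection field of rank $\nu$:
$$P(X)=\sum_{s=1}^\nu J_sX\otimes J_sX,\qquad\text{that is,}\qquad (P(X)Y,Y)=|\im\fx{X}{Y}|^2 .$$
We say that such a field is \textbf{represented}. The map $C$ in \eqref{eq:cayley} is a projection field of rank $7$, which we call a \textbf{Cayley field}.
\end{eg}

Inner products that represent orthogonal fields can be put together.

\begin{cor}\label{cor:glue}
Let $P$ and $P'$ be represented projection fields, with operators $J_s$ and $J'_t$. If $P(X)P'(X)=0$ for all $X$, then all the $J_s$ and $J'_t$ together are anticommuting orthogonal complex structures.
\end{cor}

\begin{proof}
We have $(J_sX,J'_tX)=0$ for all $X$. Hence the combined family satisfies \eqref{eq:axiomf}, and Lemma \ref{lem:para} applies.
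\end{proof}

The modulus of a para-linear inner product is symmetric in its two arguments. Every projection field shares this symmetry.

\begin{lemma}\label{lem:sym}
If $P$ is a projection field, then $(P(X)Y,Y)=(P(Y)X,X)$ for all $X,Y\in V$.
\end{lemma}

\begin{proof}
Let $P(X,Y)$ be the symmetric bilinear map with $P(X,X)=P(X)$. Differentiating $P(X)X=0$ in the direction $Y$ gives
$$P(X)Y=-2P(X,Y)X .$$
Thus $(P(X)Y,Y)=-2(P(X,Y)X,Y)$. The right side is symmetric in $X$ and $Y$, because $P(X,Y)=P(Y,X)$ is a symmetric operator.
\end{proof}

\section{The eigenprojections of an Osserman tensor}\label{sec:eigen}

Let $R$ be an Osserman tensor on $V$. Let $\lambda_0,\dots,\lambda_d$ be the distinct eigenvalues of $R_X$ on $X^\perp$ for unit $X$, with multiplicities
$$m_0\geqslant m_1\geqslant\dots\geqslant m_d,\qquad m_0+\dots+m_d=15 .$$
For $X\neq0$, the orthogonal projection onto the $i$th eigenspace is
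\begin{equation}\label{eq:pi}
\pi_i(X)=\Big(I-\frac{X\otimes X}{q(X)}\Big)\prod_{j\neq i}\frac{q(X)^{-1}R_X-\lambda_jI}{\lambda_i-\lambda_j}.
\end{equation}
Its entries are rational functions of degree $0$ whose denominators are powers of $q$. The aim of this section is to show that the first power suffices.

We begin with a known topological restriction; compare \cite{GSV,N05}.

\begin{lemma}\label{lem:adams}
We have $m_0\geqslant7$.
\end{lemma}

\begin{proof}
The eigenspaces split $TS^{15}$ into orientable subbundles of ranks $m_i$. So the clutching class of $TS^{15}$ in $\pi_{14}(SO(15))$ is a sum of classes coming from the diagonal blocks $SO(m_i)$. Each block is conjugate, in the connected group $SO(15)$, to a subgroup of the standard $SO(m_0)$. Hence the clutching class comes from $\pi_{14}(SO(m_0))$, and $S^{15}$ has $15-m_0$ pointwise independent vector fields. By Adams' theorem \cite{Adams}, $15-m_0\leqslant8$.
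\end{proof}

We now regard $\pi_i$ as a symmetric idempotent matrix over $K$. Let $\varphi_i$ be the restriction of the standard quadratic form of $K^{16}$ to the image of $\pi_i$. It is nondegenerate of dimension $m_i$. The vector $X/x_1\in K^{16}$ has squared length $\varpi$, and so
\begin{equation}\label{eq:decomp}
[\varpi]\perp\varphi_0\perp\dots\perp\varphi_d\cong16[1].
\end{equation}

For a represented field, the vectors $J_sX/x_1$ form an orthogonal basis of the image, each with squared length $\varpi$. The next result says that a rational basis of this kind always exists.

\begin{prop}\label{prop:witt}
For every $i$ we have $\varphi_i\cong m_i[\varpi]$.
\end{prop}

\begin{proof}
By \eqref{eq:pi}, the entries of $\pi_i$ are regular on $\PP^{15}_\R\setminus Q$. Over each local ring of this open set, the image of $\pi_i$ is an orthogonal summand of the standard form, and so it is nonsingular. Hence the second residues of $\varphi_i$ vanish at all prime divisors other than $Q$.

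By assertions (3) and (2) of Theorem \ref{thm:KS}, we have $\partial\varphi_i=b_i[1]$ for an integer $b_i$. By Theorem \ref{thm:CP}(3) we may take $0\leqslant b_i\leqslant15$. The class $\varphi_i-b_i[\varpi]$ is then unramified on $\PP^{15}_\R$, so it is a multiple of $[1]$. At any ordering of $K$, the form $\varphi_i$ is positive definite and $\varpi$ is positive. Comparing signatures, we get
\begin{equation}\label{eq:class}
\varphi_i=(m_i-b_i)[1]+b_i[\varpi]\qquad\text{in }W(K).
\end{equation}

We claim that $b_i\leqslant m_i$. Otherwise the forms $\varphi_i\perp(b_i-m_i)[1]$ and $b_i[\varpi]$ have the same Witt class and the same dimension, and hence are isometric. Then $b_i[\varpi]$ represents $1$, so that $\varpi$ is a sum of $b_i\leqslant15$ squares. This contradicts Theorem \ref{thm:CP}(1).

Applying $\partial$ to \eqref{eq:decomp}, we obtain
$$(1+b_0+\dots+b_d)\,[1]=0\qquad\text{in }W(k).$$
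By the claim, the integer in parentheses lies between $1$ and $16$. Since $[1]$ has order $16$, it equals $16$. Thus $b_i=m_i$ for all $i$. By \eqref{eq:class}, the forms $\varphi_i$ and $m_i[\varpi]$ have the same Witt class. They also have the same dimension, and so they are isometric.
\end{proof}

\begin{thm}\label{thm:quadratic}
For every $i$, the map $P_i(X):=|X|^2\pi_i(X)$ is a projection field of rank $m_i$.
\end{thm}

\begin{proof}
We only have to show that $P_i$ is a polynomial. Since
$$P_0(X)=|X|^2I-X\otimes X-\sum_{i\geqslant1}P_i(X),$$
it is enough to treat $i\geqslant1$. Put $\mu_i=\lambda_i-\lambda_0\neq0$. The matrix
$$B_X:=R_X-\lambda_0\big(|X|^2I-X\otimes X\big)=q\sum_{i\geqslant1}\mu_i\pi_i$$
has polynomial entries.

Fix $u\in V$. By Proposition \ref{prop:witt}, there are $c_{is}\in K$ such that
$$(\pi_iu,u)=(\pi_iu,\pi_iu)=\varpi\sum_{s=1}^{m_i}c_{is}^2 .$$
It follows that
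\begin{equation}\label{eq:squares}
\frac{|B_Xu|^2}{q^2}=\varpi\sum_{i\geqslant1}\sum_{s=1}^{m_i}(\mu_ic_{is})^2 .
\end{equation}
We may assume that not all these $c_{is}$ vanish. Let $w$ be the least of their valuations.

By Lemma \ref{lem:adams}, the double sum in \eqref{eq:squares} has $15-m_0\leqslant8$ terms. Since $8[1]$ is anisotropic over the residue field $k$, the terms of least valuation cannot cancel. So the right side of \eqref{eq:squares} has valuation exactly $1+2w$. The left side has valuation at least $-2$. As $1+2w$ is odd, we conclude that $1+2w\geqslant-1$. Therefore
$$v\big((\pi_iu,u)\big)\geqslant-1\qquad(i\geqslant1).$$

Thus $q\,(\pi_iu,u)$ has no pole along $Q$. Its denominator is a power of the irreducible polynomial $q$, so it is a polynomial, homogeneous of degree $2$. Polarizing in $u$ shows that the same holds for every entry of $P_i$.
\end{proof}

\section{The representation theorem}\label{sec:rep}

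In this section we decide which projection fields come from para-linear inner products. We need a fact about quadratic maps between spheres. It is due to Wood \cite{Wood} and Yiu \cite{Yiu}, and we include the short proof.

\begin{lemma}\label{lem:quadmap}
Let $r\leqslant8$, and let $A_0,\dots,A_r$ be symmetric operators on $V$. Suppose that the map
$$\eta(X)=\big((A_0X,X),\dots,(A_rX,X)\big)$$
satisfies $|\eta(X)|=|X|^2$. Then either $\eta(X)=|X|^2e$ for a fixed unit vector $e$, or $r=8$ and $A_0,\dots,A_8$ is a Clifford system.
\end{lemma}

\begin{proof}
For a unit vector $e\in\R^{r+1}$ put $A_e=\sum e_\alpha A_\alpha$. Since $(A_eX,X)=(\eta(X),e)\leqslant|X|^2$, we have $A_e\leqslant I$ and
$$W_e:=\ker(A_e-I)=\{X\in V:\ \eta(X)=|X|^2e\}.$$
Assume that $\eta$ is not constant on $S^{15}$, and let $e\in\eta(S^{15})$. Then $W_e$ and $W_e^\perp$ are both nonzero.

Take a unit vector $X\in W_e$ and any $Y\in W_e^\perp$. Writing $\eta(X,Y)$ for the polarization of $\eta$, we have
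$$\big|e+2t\,\eta(X,Y)+t^2\eta(Y)\big|^2=\big(1+t^2|Y|^2\big)^2 .$$
The coefficients of $t$ and $t^2$ give
$$(\eta(X,Y),e)=0,\qquad 2|\eta(X,Y)|^2=((I-A_e)Y,Y).$$
The last quantity is positive for $Y\neq0$. So the bilinear map
$$\eta\colon W_e\times W_e^\perp\to e^\perp\cong\R^r$$
has no zero divisors, and both $W_e$ and $W_e^\perp$ have dimension at most $r$. This forces $r=8$ and $\dim W_e=8$.

Furthermore, $Y\mapsto\eta(X,Y)$ maps $W_e^\perp$ onto $e^\perp$. Hence $\eta\colon S^{15}\to S^8$ is a submersion, and so it is surjective. For every unit $e$, the $\pm1$-eigenspaces $W_{\pm e}$ of $A_e$ therefore both have dimension $8$. Thus $A_e^2=I$, and polarization in $e$ gives the Clifford relations.
\end{proof}

Let $P$ be a projection field of rank $m$. We put
$$\Pi(X)=P(X)+X\otimes X,\qquad h(X,Y)=(\Pi(X)Y,Y).$$
If $P$ is represented, then $h(X,Y)=|\fx{X}{Y}|^2$. In general, the definition and Lemma \ref{lem:sym} give
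\begin{equation}\label{eq:h}
\Pi(X)^2=|X|^2\Pi(X),\qquad h(X,Y)=h(Y,X),\qquad h(X,X)=|X|^4 .
\end{equation}
For $z=(X,Y)\in V\oplus V$ we define
\begin{equation}\label{eq:G}
G(z)=\big(|X|^2-|Y|^2\big)^2+4h(X,Y),\qquad F(z)=|z|^4-2G(z).
\end{equation}

\begin{prop}\label{prop:CM}
We have
$$|\nabla G|^2=16|z|^2G,\qquad \Delta G=8(m+2)|z|^2 .$$
Consequently $F$ satisfies \eqref{eq:CM} with $n_1=m+1$ and $n_2=14-m$.
\end{prop}

\begin{proof}
Write $\delta=|X|^2-|Y|^2$. By the symmetry of $h$,
$$\nabla_XG=4\delta X+8\Pi(Y)X,\qquad \nabla_YG=-4\delta Y+8\Pi(X)Y .$$
From \eqref{eq:h} we get
$$(X,\Pi(Y)X)=(Y,\Pi(X)Y)=h,\qquad |\Pi(Y)X|^2=|Y|^2h,\qquad |\Pi(X)Y|^2=|X|^2h .$$
The two mixed terms in $|\nabla G|^2$ cancel, and we obtain
$$|\nabla G|^2=16\delta^2|z|^2+64|z|^2h=16|z|^2G .$$
Next, $\Delta(\delta^2)=8|z|^2$ and
$$\Delta h=2\tr\Pi(X)+2\tr\Pi(Y)=2(m+1)|z|^2,$$
which gives the formula for $\Delta G$.

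Finally, using $(z,\nabla G)=4G$ and $\Delta|z|^4=136|z|^2$, we find
\begin{align*}
|\nabla F|^2&=16|z|^6-64|z|^2G+4|\nabla G|^2=16|z|^6,\\
\Delta F&=\big(136-16(m+2)\big)|z|^2=8(13-2m)|z|^2 .
\end{align*}
These are the equations \eqref{eq:CM}.
\end{proof}

\begin{thm}[\textbf{Representation theorem}]\label{thm:rep}
Let $P$ be a projection field of rank $m$ on $\R^{16}$.
\begin{enumerate}
\item If $1\leqslant m\leqslant6$, then $P$ is represented by a para-linear inner product.
\item If $m=7$, then $P$ is represented, or $P^\perp$ is represented, or $P$ is a Cayley field.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{prop:CM} and Theorem \ref{thm:iso}, there is a Clifford system $S_0,\dots,S_r$ on $V\oplus V$ such that $\sum_\alpha(S_\alpha z,z)^2$ equals either $|z|^4-G$ or $G$.

\smallskip
\emph{Case 1: $\sum_\alpha(S_\alpha z,z)^2=|z|^4-G$.} By \eqref{eq:G}, this reads
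$$\sum_{\alpha=0}^r(S_\alpha z,z)^2=4|X|^2|Y|^2-4h(X,Y)=4(P^\perp(X)Y,Y).$$
The right side vanishes if $X=0$ or $Y=0$. So the diagonal blocks of each $S_\alpha$ vanish, and
\begin{equation}\label{eq:offdiag}
S_\alpha(X,Y)=(B_\alpha^{T}Y,\,B_\alpha X),\qquad B_\alpha^{T}B_\beta+B_\beta^{T}B_\alpha=2\delta_{\alpha\beta}I
\end{equation}
for some operators $B_\alpha$ on $V$. Hence
$$P^\perp(X)=\sum_{\alpha=0}^rB_\alpha X\otimes B_\alpha X .$$
Since $(P^\perp(X)X,X)=0$, each $B_\alpha$ is skew-symmetric. By \eqref{eq:offdiag}, the $B_\alpha$ are anticommuting orthogonal complex structures, so $P^\perp$ is represented. Its rank $15-m$ is then at most $8$, which forces $m=7$.

\smallskip
\emph{Case 2: $\sum_\alpha(S_\alpha z,z)^2=G$.} The Laplacian of the left side is $8(r+1)|z|^2$. By Proposition \ref{prop:CM}, we have $r=m+1\leqslant8$.

Let $A_\alpha$ be the compression of $S_\alpha$ to $V\oplus0$, and let $\eta(X)=((A_\alpha X,X))_\alpha$. Then
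$$|\eta(X)|^2=G(X,0)=|X|^4 .$$
We consider the two alternatives of Lemma \ref{lem:quadmap} in turn.

Suppose first that $\eta$ is constant on the unit sphere. After an orthogonal change of the index, we have $A_0=I$. Since $S_0$ is an orthogonal involution of trace zero, it follows that $S_0(X,Y)=(X,-Y)$. The operators $S_1,\dots,S_{m+1}$ anticommute with $S_0$, and so they have the form \eqref{eq:offdiag}. Comparison with \eqref{eq:G} gives
$$h(X,Y)=\sum_{\alpha=1}^{m+1}(B_\alpha X,Y)^2 .$$
Because $h(X,X)=|X|^4$, the quadratic map $X\mapsto((B_\alpha X,X))_\alpha$ sends $S^{15}$ into $S^m$. As $m\leqslant7$, Lemma \ref{lem:quadmap} shows that it is constant there. After another orthogonal change of the index,
$$(B_{m+1}X,X)=|X|^2,\qquad (B_\alpha X,X)=0\quad(1\leqslant\alpha\leqslant m).$$
The operator $B_{m+1}$ is orthogonal, so $B_{m+1}=I$. The operators $B_1,\dots,B_m$ are skew-symmetric and satisfy \eqref{eq:offdiag}. They define a para-linear inner product with $h(X,Y)=|\fx{X}{Y}|^2$. Thus $P$ is represented.

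Suppose next that $r=8$ and $A_0,\dots,A_8$ is a Clifford system. Then $m=7$. Both $S_\alpha$ and its compression $A_\alpha$ are orthogonal, so $S_\alpha=A_\alpha\oplus A'_\alpha$ for some symmetric $A'_\alpha$. Put $\eta'(Y)=((A'_\alpha Y,Y))_\alpha$. Then
$$G(X,Y)=|\eta(X)+\eta'(Y)|^2,\qquad |\eta'(Y)|=|Y|^2 .$$
Comparison with \eqref{eq:G} gives
$$2h(X,Y)=|X|^2|Y|^2+(\eta(X),\eta'(Y)).$$
Setting $Y=X$, we get $(\eta(X),\eta'(X))=|X|^4$. This is the case of equality in the Cauchy--Schwarz inequality, so $\eta'=\eta$. Hence
$$\Pi(X)=\frac12\Big(|X|^2I+\sum_{\alpha=0}^8(A_\alpha X,X)A_\alpha\Big),$$
and $P$ is the Cayley field \eqref{eq:cayley}.
\end{proof}

\begin{rem}
Tensors whose Jacobi operator has two eigenvalues were studied by Chi \cite{Chi91}, under a second axiom on the eigenspaces. No such axiom is needed in Theorem \ref{thm:rep}.
\end{rem}

\section{The Osserman conjecture}\label{sec:main}

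It remains to assemble the eigenprojections. The following lemma shows that a Cayley field leaves no room for a third eigenvalue.

\begin{lemma}\label{lem:noJ}
There is no orthogonal complex structure $J$ on $V$ such that $JX\perp L_X$ for all unit vectors $X$.
\end{lemma}

\begin{proof}
Such a $J$ maps every octonionic line into its orthogonal complement. So it interchanges the two eigenspaces of each $A_\alpha$, and hence anticommutes with each $A_\alpha$. It then anticommutes with the product of the nine operators $A_\alpha$, which contradicts \eqref{eq:volume}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
We keep the notation of Section \ref{sec:eigen}. By Theorem \ref{thm:quadratic}, the $P_i$ are projection fields, and $P_i(X)P_j(X)=0$ for $i\neq j$. For each $j$ we have
\begin{equation}\label{eq:expand}
R_X=\lambda_j\big(|X|^2I-X\otimes X\big)+\sum_{i\neq j}(\lambda_i-\lambda_j)P_i(X).
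\end{equation}
By Corollary \ref{cor:glue}, $R$ has a Clifford structure as soon as all but at most one of the $P_i$ are represented.

If $m_i\leqslant6$ for all $i\geqslant1$, this is the case by Theorem \ref{thm:rep}(1). Otherwise $m_0\geqslant m_1\geqslant7$, and the multiplicities are $(8,7)$ or $(7,7,1)$. In both cases we apply Theorem \ref{thm:rep}(2) to $P_1$.

\smallskip
\emph{Multiplicities $(8,7)$.} If $P_1$ or $P_1^\perp=P_0$ is represented, then $R$ has a Clifford structure. If $P_1$ is a Cayley field, then \eqref{eq:expand} with $j=0$ has the form \eqref{eq:cayleystructure}, and $R$ has a Cayley structure.

\smallskip
\emph{Multiplicities $(7,7,1)$.} By Theorem \ref{thm:rep}(1),
$$P_2(X)=JX\otimes JX$$
for an orthogonal complex structure $J$. The vector $JX$ is orthogonal to $X$ and to the image of $P_1(X)$. By Lemma \ref{lem:noJ}, $P_1$ is not a Cayley field. If $P_1$ is represented, then $R$ has a Clifford structure.

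Suppose finally that $P_1^\perp=P_0+P_2$ is represented, with operators $J_1,\dots,J_8$. For unit $X$, the vector $JX$ lies in the span of the orthonormal vectors $J_sX$. So the quadratic map
$$X\mapsto\big((JX,J_1X),\dots,(JX,J_8X)\big)$$
sends $S^{15}$ into $S^7$. By Lemma \ref{lem:quadmap} it is constant there. After an orthogonal change of the index $s$, we have $J=J_8$. Then
$$P_0(X)=\sum_{s=1}^7J_sX\otimes J_sX$$
is represented as well, and $R$ has a Clifford structure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
Assertion (2) follows from Theorems \ref{thm:alg} and \ref{thm:N}.

In dimensions other than $16$, assertion (1) is proved in \cite{Chi88,N04,N05}. In dimension $16$ it follows from (2) by a standard argument, which we recall. Let $(M,g)$ be pointwise Osserman of dimension $16$. Then $\tr R_X$ is constant on each unit tangent sphere, so $g$ is Einstein. Its Weyl tensor $W$ differs from $R$ by a tensor of constant curvature, and hence $M$ is conformally Osserman. By (2), we can write locally
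$$g=e^{2f}g_0,$$
where $g_0$ is flat or rank-one symmetric.

If $g_0$ has constant curvature, then $W=0$, and the Einstein metric $g$ has constant curvature. Otherwise, we use the fact that the Weyl tensor of an Einstein metric is divergence free. This applies to both $g$ and $g_0$. The conformal transformation law for the divergence of $W$ then gives
$$W(\nabla f,\cdot,\cdot,\cdot)=0 .$$
But in a rank-one symmetric space of nonconstant curvature, the Jacobi operator $W_X$ is nonzero for every $X\neq0$. Hence $\nabla f=0$, and $g$ is locally homothetic to $g_0$.
\end{proof}

\begin{rem}
The hypothesis $n>4$ in Theorem \ref{thm:geom}(2) cannot be dropped. Every half conformally flat $4$-manifold is conformally Osserman, and in dimension $3$ the Weyl tensor always vanishes.
\end{rem}

\end{document}
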